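\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}
\newtheorem*{reone}{Theorem~\ref{thm:main} (restated)}
\newtheorem*{retwo}{Theorem~\ref{thm:count} (restated)}
\newtheorem*{rethree}{Theorem~\ref{thm:build} (restated)}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\mw}{\mathrm{mw}}
\newcommand{\pat}{\mathrm{pat}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\reach}{\mathrm{reach}}
\newcommand{\Oof}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
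\newcommand{\ZZ}{\mathcal{Z}}

\title{Profile complexity and polynomial-time\\ approximation of merge-width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that, for a graph $G$ and a positive integer $r$, computes a
construction sequence of $G$ whose radius-$r$ width is bounded in terms of $r$ and the
radius-$4^{3r+1}$ merge-width of $G$. It runs in polynomial time, with an exponent that
depends neither on $r$ nor on the width. Hence decompositions of bounded width can be
found efficiently on every class of bounded merge-width, which settles a problem left
open by Dreier and Toru\'nczyk~\cite{DT}. The proof has two parts. First, in a graph of
bounded merge-width, a fixed number of rounds of color refinement around any vertex set
$W$ produces only $\Oof(|W|)$ classes. Second, this linear bound pays for a closure
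process that builds all levels of a decomposition simultaneously.
\end{abstract}

\section{Introduction}

\paragraph*{Merge-width.}
Classes of bounded expansion and classes of bounded twin-width~\cite{tww} are two
incomparable settings in which first-order properties can be decided efficiently.
Dreier and Toru\'nczyk~\cite{DT} unified them by the notion of merge-width, which is based
on the following kind of decomposition.

\begin{definition}\label{def:mw}
A \emph{construction sequence} of a graph $G$ maintains a partition of $V(G)$ and a set of
\emph{resolved} pairs of distinct vertices. Initially all parts are singletons and no pair
is resolved. A step either \emph{merges} two parts, or \emph{resolves} all unresolved pairs
between two (possibly equal) parts. The latter is allowed only if these pairs are all edges
or all non-edges of $G$. In the end there is one part and every pair is resolved.

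The \emph{radius-$r$ width} of the sequence is the maximum, over all moments and all
vertices $v$, of the number of parts that can be reached from $v$ along at most $r$
resolved pairs. The \emph{radius-$r$ merge-width} $\mw_r(G)$ is the least radius-$r$ width
of a construction sequence of $G$. A class $\CC$ has \emph{bounded merge-width} if
$\sup_{G\in\CC}\mw_r(G)$ is finite for every $r$.
\end{definition}

\paragraph*{Computing decompositions.}
The model checking algorithm of~\cite{DT} expects a construction sequence on input. Its
running time depends on the width of this sequence at a radius determined by the formula.
For sparse graphs the analogous requirement is harmless, because orders with small
generalized coloring numbers can be computed~\cite{Dvorak}. For merge-width, the
corresponding problem was left open.

\begin{question}[\cite{DT}]\label{q:main}
Let $\CC$ be a class of bounded merge-width. Given $G\in\CC$ and $r$, can one efficiently
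compute a construction sequence of $G$ whose radius-$r$ width is bounded in terms of $\CC$
and $r$ only?
\end{question}

Drabik et al.~\cite{variants} gave an approximation algorithm with running time
$2^n\cdot n^{\Oof(1)}$. Dreier, M\"ahlmann, McCarty, Pilipczuk, and
Toru\'nczyk~\cite{DMMPT} gave a polynomial-time algorithm for $r=1$, which achieves width
$\Oof(\log n)$ on classes of bounded merge-width. Very recently it was shown that
monadically dependent classes have radius-$r$ merge-width $n^{o(1)}$ for every
$r$~\cite{DMPT}, and that first-order model checking is fixed-parameter tractable on
them~\cite{DMT}. The last result covers classes of bounded merge-width, but it does not
answer Question~\ref{q:main}. To our knowledge, no polynomial-time algorithm with a width
guarantee independent of $n$ was known, even for $r=1$.

\paragraph*{Profile complexity.}
We start from an idea in the work of Eickmeyer et al.~\cite{EGKKPRS} on kernelization in
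nowhere dense classes. They classify all vertices by their distance profiles on a set $W$,
and prove that the number of profiles is almost linear in $|W|$. They combine this count
with the Closure Lemma of Drange et al.~\cite{Drange}, which enlarges $W$ a little so that
every vertex interacts with only a few elements of it.

In a dense graph, distances may carry no information. We therefore use profiles that treat
edges and non-edges alike. Give every vertex of $W$ its own color, and give one common
color to the remaining vertices. Then, for $j$ rounds, refine the coloring by recording
which colors each vertex sees among its neighbors and among its non-neighbors. The
\emph{depth-$j$ profile complexity} $\nu_j(G)$ is the maximum, over all $W$, of the number
of resulting colors divided by $|W|+1$. The formal definition is in
Section~\ref{sec:prelim}.

\paragraph*{Our results.}
We answer Question~\ref{q:main} affirmatively, with one algorithm for all classes.

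\begin{theorem}\label{thm:main}
There are a computable function $f$ and a deterministic algorithm that, given an $n$-vertex
graph $G$ and an integer $r\ge1$, outputs in time $n^{\Oof(1)}$ a construction sequence of
$G$ of radius-$r$ width at most $f\bigl(r,\mw_{4^{3r+1}}(G)\bigr)$.
\end{theorem}

The algorithm needs no advance bound on the width. For example, it turns a graph of
twin-width $d$, given without a contraction sequence, into a construction sequence whose
radius-$r$ width depends only on $d$ and $r$. Theorem~\ref{thm:main} follows from the next
two statements.

\begin{theorem}\label{thm:count}
There is a computable function $g$ such that $\nu_j(G)\le g\bigl(j,\mw_{4^{j+1}}(G)\bigr)$
for every graph $G$ and every $j\ge0$.
\end{theorem}

\begin{theorem}\label{thm:build}
There is a deterministic algorithm that, given an $n$-vertex graph $G$ and an integer
$r\ge1$, outputs in time $n^{\Oof(1)}$ a construction sequence of $G$ of radius-$r$ width
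at most $(2\lceil\nu_{3r}(G)\rceil)^{\Oof(r)}$.
\end{theorem}

Theorem~\ref{thm:count} extends the linear bound on neighborhood complexity due to Bonamy
and Geniet~\cite{BG}. Like them, we look at the first moment at which two parameters become
indistinguishable in an optimal sequence. In our case the parameters are whole color
classes, which may be scattered over the graph, and most of the work goes into controlling
them. Counting types of bounded depth over a parameter set is also an ingredient
of~\cite{DMT}, where polynomial bounds are proved for monadically dependent classes.

For Theorem~\ref{thm:build} we construct a chain $W_0\supseteq W_1\supseteq\dots$ of vertex
sets, each closed relative to the profiles on a larger one. Closing one set enlarges all the
larger sets, so it may spoil work done earlier. We therefore use closure rules whose total
cost can be charged to the \emph{final} number of profiles, in whatever order they are
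applied. Linearity of this number then keeps the whole chain small. Describing a
decomposition by neighborhoods in a chain of sets is in the spirit of the definable flips
of~\cite{Tor} and the definable merge-width of~\cite{variants}. Our
Lemma~\ref{lem:forced} is a variant of the metric conversion lemma of Bonnet et
al.~\cite{sep}.

\paragraph*{Organization.}
Section~\ref{sec:prelim} introduces profiles and flips. We prove Theorem~\ref{thm:count} in
Section~\ref{sec:count}, and Theorems~\ref{thm:build} and~\ref{thm:main} in
Section~\ref{sec:build}. We close with open problems in Section~\ref{sec:conclusion}.

\section{Preliminaries}\label{sec:prelim}

\paragraph*{Notation.}
Throughout, $G$ is a simple graph with vertex set $V$ and $n=|V|\ge1$. We write $N(v)$ for
the open neighborhood of $v$. We put $E(u,v)=1$ if $u$ and $v$ are adjacent and $E(u,v)=0$
otherwise; in particular $E(v,v)=0$. We call $E(u,v)$ the \emph{value} of the pair
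$\{u,v\}$. For a partition $\PP$ of $V$, the class containing $v$ is denoted $\PP(v)$. The
\emph{zone} of two possibly equal classes $A,A'\in\PP$ is the set of pairs $\{a,a'\}$ with
$a\in A$, $a'\in A'$, and $a\ne a'$. Logarithms are binary.

\paragraph*{Profiles.}
The \emph{pattern} of a vertex $v$ on a non-empty set $Z\subseteq V$ is
\[\pat(v,Z)=\{E(v,z): z\in Z\}.\]
It takes one of three values. For $W\subseteq V$, let $\QQ_0(W)$ be the partition into the
singletons of $W$ and the set $V\setminus W$, if the latter is non-empty. Two vertices are
in the same class of $\QQ_{j+1}(W)$ if they are in the same class of $\QQ_0(W)$ and have the
same pattern on every class of $\QQ_j(W)$. We define
\[\nu_j(G)=\max_{W\subseteq V}\frac{|\QQ_j(W)|}{|W|+1}.\]
We also use a simpler partition $\BB(W)$. Two vertices are in the same class of $\BB(W)$ if
they are in the same class of $\QQ_0(W)$ and have the same neighbors in $W$. Note that
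$\BB(V)$ consists of singletons.

\begin{lemma}\label{lem:mono}
Let $W\subseteq W'\subseteq V$ and $j\ge0$. Then $\QQ_{j+1}(W)$ refines $\QQ_j(W)$, and
$\QQ_j(W')$ refines $\QQ_j(W)$. Moreover, $\QQ_1(W)$ and $\BB(W')$ refine $\BB(W)$.
\end{lemma}
\begin{proof}
The pattern on a union of sets is the union of the patterns on these sets. So the patterns
of a vertex on a partition determine its patterns on every coarser partition, and the first
two statements follow by induction on $j$. The last statement is immediate from the
definitions.
\end{proof}

The sequence $\QQ_0(W),\QQ_1(W),\dots$ stabilizes after at most $n$ rounds. Hence $\QQ_j(W)$
can be computed in time $n^{\Oof(1)}$, whatever $j$ is.

\paragraph*{Flips.}
Let $\PP$ be a partition of $V$ and let $d\colon\PP\times\PP\to\{0,1\}$ be symmetric. The
corresponding \emph{$\PP$-flip} of $G$ is the graph on $V$ in which $u$ and $v$ are adjacent
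if and only if $E(u,v)\ne d(\PP(u),\PP(v))$. We apply this rule also when $u=v$, so flips
may have loops.

\section{Profile complexity of graphs of bounded merge-width}\label{sec:count}

Fix a construction sequence of $G$ of radius-$\rho$ width $k$. Its \emph{states} are the
pairs $(\PP,R)$ consisting of the current partition and the current set of resolved pairs.
The pairs of a zone of $\PP$ that lie outside $R$ will later be resolved in a single step,
so they have a common value. We denote it by $e(A,A')$, where $A,A'$ are the parts defining
the zone, and we choose it arbitrarily if there are no such pairs.

We insert intermediate states so that pairs enter $R$ one at a time. In these states, the
unresolved pairs of each zone still have a common value, and the width is still at most
$k$.

In a given state, distances, diameters of sets, and balls $\Ball_b(v)$ of radius $b$ are
measured in the graph $(V,R)$. Thus a ball of radius at most $\rho$ meets at most $k$ parts.
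A vertex $y$ \emph{touches} a set $Z$ if $\dist(y,Z)\le1$. We will repeatedly use that
\begin{equation}\label{eq:default}
\pat(y,Z)=\{e(\PP(y),\PP(z)): z\in Z\}\qquad\text{whenever $y$ does not touch $Z$.}
\end{equation}

Fix $W\subseteq V$ and write $\QQ_\ell=\QQ_\ell(W)$. Let
\[c_\ell=4^{\ell+1}-3,\qquad \kappa_0=1,\qquad
\kappa_\ell=k\cdot2^{k+1}\cdot3^{\kappa_{\ell-1}}\quad(\ell\ge1).\]
Observe that $c_\ell\ge4(c_{\ell-1}+2)$. In a given state, a class of $\QQ_\ell$ is
\emph{narrow} if its diameter is at most $c_\ell$, and \emph{wide} otherwise. We first show
that wide classes are locally rare.

\begin{lemma}\label{lem:wide}
If $b+c_\ell\le\rho$, then in every state, every ball of radius $b$ meets at most
$\kappa_\ell$ wide classes of $\QQ_\ell$.
\end{lemma}
\begin{proof}
We use induction on $\ell$. For $\ell=0$, only $V\setminus W$ can be wide. Let $\ell\ge1$,
put $c=c_{\ell-1}$, and fix a vertex $v$. For every wide class $X\in\QQ_\ell$ meeting
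$\Ball_b(v)$, choose $x\in X\cap\Ball_b(v)$. As the diameter of $X$ exceeds $4(c+2)$, we can
also choose $x'\in X$ with
\begin{equation}\label{eq:far}
\dist(x,x')>2(c+2).
\end{equation}
The \emph{signature} of $X$ consists of
\begin{itemize}
\item the part $\PP(x)$;
\item the values $e(\PP(x'),A)$ for all parts $A$ meeting $\Ball_{b+1+c}(v)$; and
\item the patterns of $x$ on the wide classes of $\QQ_{\ell-1}$ that meet $\Ball_{b+1}(v)$.
\end{itemize}
Since $b+1+c\le\rho$, the induction hypothesis shows that there are at most
$k\cdot2^k\cdot3^{\kappa_{\ell-1}}$ signatures. It suffices to prove that at most two
classes share a signature.

Let $X_1,\dots,X_m$ be distinct classes with the same signature, and let $x_i,x_i'$ be the
vertices chosen in $X_i$. Wide classes are not singletons, so all $X_i$ lie in
$V\setminus W$. They are therefore told apart by their patterns on the classes
$Z\in\QQ_{\ell-1}$. If $Z$ is disjoint from $\Ball_{b+1}(v)$, then all $X_i$ have the same
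pattern on $Z$, by~\eqref{eq:default}. If $Z$ is wide and meets this ball, the same holds by
the definition of the signature.

So let $Z$ be narrow and meet $\Ball_{b+1}(v)$. Then $Z\subseteq\Ball_{b+1+c}(v)$, and hence
the sets
\[\alpha(Z)=\{e(\PP(x_i),\PP(z)):z\in Z\}\quad\text{and}\quad
\beta(Z)=\{e(\PP(x_i'),\PP(z)):z\in Z\}\]
do not depend on $i$. Two vertices touching $Z$ are at distance at most $c+2$, so at most
one of $x_i,x_i'$ touches $Z$. The pattern of $X_i$ on $Z$ equals $\alpha(Z)$ if $x_i$ does
not touch $Z$, and it equals $\beta(Z)$ if $x_i'$ does not touch $Z$. Thus $Z$ can
distinguish between the classes $X_i$ only if $\alpha(Z)\ne\beta(Z)$. In that case, for
every $i$, exactly one of $x_i,x_i'$ touches $Z$.

Let $\DD$ be the family of these classes $Z$ with $\alpha(Z)\neq\beta(Z)$, and let
$\DD_i\subseteq\DD$ consist of those touched by $x_i$. Then $\DD_i$ determines all patterns
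of $X_i$, so $\DD_1,\dots,\DD_m$ are pairwise different. Consider two of them, and name them
so that $\DD_i\setminus\DD_h\ne\emptyset$. Then $\dist(x_i,x_h')\le c+2$.

If $\DD_i\cap\DD_h\ne\emptyset$, then $\dist(x_i,x_h)\le c+2$, which
contradicts~\eqref{eq:far} for $X_h$. If $\DD_i\cup\DD_h\ne\DD$, then
$\dist(x_i',x_h')\le c+2$, which contradicts~\eqref{eq:far} for $X_i$. Hence any two of the
families are complements of each other in $\DD$, and so $m\le2$.
\end{proof}

We can now count the profiles.

\begin{retwo}
There is a computable function $g$ such that $\nu_j(G)\le g\bigl(j,\mw_{4^{j+1}}(G)\bigr)$
for every graph $G$ and every $j\ge0$.
\end{retwo}
\begin{proof}
Let $\rho=4^{j+1}$ and $k=\mw_\rho(G)$, and use the setting above with an optimal sequence.
Fix $\ell<j$ and put $c=c_\ell$, so that $2c+2\le\rho$. Let
\[\lambda_\ell=3(\kappa_\ell+2^k)\qquad\text{and}\qquad\mu_\ell=2k\cdot3^{\lambda_\ell}.\]
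For $\ZZ\subseteq\QQ_\ell$, the \emph{$\ZZ$-vector} of a vertex $y$ is
$(\pat(y,Z))_{Z\in\ZZ}$.

\begin{claim}\label{cl:twins}
If $|\ZZ|\ge2$, then there are distinct $Z,Z'\in\ZZ$ such that the vertices $y$ with
$\pat(y,Z)\ne\pat(y,Z')$ have at most $\mu_\ell$ different $\ZZ$-vectors.
\end{claim}
\begin{proof}
Consider the first state in which two distinct narrow classes $Z,Z'\in\ZZ$ meet exactly the
same parts. Such a state exists, because in the last state all classes are narrow and there
is one part. It is not the initial state, because the classes are disjoint.

In the preceding state, a ball of radius $c+2$ meets at most $\kappa_\ell$ wide classes, by
Lemma~\ref{lem:wide}. The narrow classes of $\ZZ$ that meet this ball are contained in a
ball of radius $2c+2$, and they meet pairwise different sets of parts. So there are at most
$2^k$ of them. At most one pair is resolved between the two states. Hence a ball of the
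considered state is covered by three balls of the same radius in the preceding state,
centered at its own center and at the ends of that pair. Consequently, in the considered
state every ball of radius $c+2$ meets at most $\lambda_\ell$ classes of $\ZZ$.

Pick $z\in Z$ and $z'\in Z'$. By~\eqref{eq:default}, a vertex $y$ with
$\pat(y,Z)\ne\pat(y,Z')$ touches $Z$ or $Z'$, so it lies in $\Ball_{c+1}(z)$ or in
$\Ball_{c+1}(z')$. Again by~\eqref{eq:default}, the $\ZZ$-vector of a vertex
$y\in\Ball_{c+1}(z)$ is determined by $\PP(y)$ and by the patterns of $y$ on the classes of
$\ZZ$ that meet $\Ball_{c+2}(z)$. This leaves at most $k\cdot3^{\lambda_\ell}$
possibilities. The same holds for $z'$.
\end{proof}

A $\ZZ$-vector with equal entries at $Z$ and $Z'$ is determined by its restriction to
$\ZZ\setminus\{Z\}$. A single class gives at most $3\le\mu_\ell$ vectors. So by
Claim~\ref{cl:twins} and induction on $|\ZZ|$, the number of $\ZZ$-vectors is at most
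$\mu_\ell|\ZZ|$ for every non-empty $\ZZ$. Taking $\ZZ=\QQ_\ell$ gives
\[|\QQ_{\ell+1}|\le|W|+\mu_\ell|\QQ_\ell|\le(1+\mu_\ell)|\QQ_\ell|.\]
As $|\QQ_0|\le|W|+1$, we can set $g(j,k)=\prod_{\ell<j}(1+\mu_\ell)$.
\end{proof}

\section{Computing construction sequences}\label{sec:build}

We first describe which pairs will be resolved when we pass through a chain of partitions.
Then we compute a suitable chain and bound its width.

\paragraph*{Forced pairs.}
Let $\PP$ be a partition of $V$. A pair $\{x,y\}$ of distinct vertices is \emph{forced} for
$\PP$ if there are $a\in\PP(x)$ and $b\in\PP(y)$ with
\[E(x,b)=E(a,b)=E(a,y)\ne E(x,y).\]
The condition is symmetric in $x$ and $y$, and the four vertices need not be distinct. Let
$R(\PP)$ be the set of forced pairs.

\begin{lemma}\label{lem:forced}
Let $\PP$ be a partition of $V$.
\begin{enumerate}
\item[(a)] If $\PP$ refines $\PP'$, then $R(\PP)\subseteq R(\PP')$.
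\item[(b)] The ends of a pair from $R(\PP)$ are at distance at most $3$ in every $\PP$-flip
of $G$.
\item[(c)] Suppose that $\BB(W)$ refines $\PP$ and that $W$ meets every class of $\PP$. Then
in every zone of $\BB(W)$, the pairs outside $R(\PP)$ have a common value.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is immediate. For (b), note that a $\PP$-flip contains either the edge $xy$ or the
walk $x,b,a,y$.

For (c), let $x,x'$ be in one class of $\BB(W)$, and let $y,y'$ be in one class of $\BB(W)$.
Suppose that $\{x,y\}$ and $\{x',y'\}$ are pairs outside $R(\PP)$ with $E(x,y)=1$ and
$E(x',y')=0$. If $E(x,y')=E(x',y)=0$, then $(a,b)=(x',y')$ shows that $\{x,y\}$ is forced.
If $E(x,y')=E(x',y)=1$, then $(a,b)=(x,y)$ shows that $\{x',y'\}$ is forced.

So, exchanging $x,x'$ with $y,y'$ if necessary, we have $E(x,y')=1$ and $E(x',y)=0$. Take
$b\in W\cap\PP(y)$; then $E(x,b)=E(x',b)$. If this value is $0$, then $a=x'$ shows that
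$\{x,y\}$ is forced. If it is $1$, then $a=x$ shows that $\{x',y'\}$ is forced. Every case
gives a contradiction.
\end{proof}

\paragraph*{The closure process.}
The process takes an integer $C\ge1$ as a parameter. Put
\[\lambda=36C,\qquad K=(16C\lambda^3)^2,\qquad T=9CK^2,\qquad L=\lceil\log(n+1)\rceil+3.\]
We maintain sets $W_0\supseteq W_1\supseteq\dots\supseteq W_L$. Initially $W_0=W_1=W_2=V$
and the other sets are empty. To \emph{insert} a vertex \emph{at level $i$} means to add it
to $W_0,\dots,W_i$. We write
\[\BB_i=\BB(W_i)\qquad\text{and}\qquad\Pi_i=\QQ_{3r}(W_i).\]
By Lemma~\ref{lem:mono}, these partitions only get finer during the process, and at every
moment $\Pi_i$ refines $\BB_i$, which refines $\BB_{i+1}$.

For $S\subseteq V$, let $\|S\|_i$ be the number of classes of $\Pi_i$ that meet $S$. For
$3\le i\le L$, the \emph{defect} of a vertex $y$ at level $i$ is
\[\sum_{X\in\BB_i}\min\bigl(\|X\cap N(y)\|_{i-3},\ \|X\setminus N(y)\|_{i-3}\bigr).\]
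It measures how far $N(y)$ is from being a union of classes of $\BB_i$, and it is $0$ for
$y\in W_i$. A class $X\in\BB_i$ is \emph{large} if $\|X\|_{i-3}\ge T$. Finally, three
distinct vertices of a set $Y$ form a \emph{probe} of $Y$ if the following holds for every
$y\in V$: whenever one of the sets $Y\cap N(y)$ and $Y\setminus N(y)$ has at most $K$
elements, it contains at most one of the three vertices.

We apply the following rules exhaustively, for $3\le i\le L$, in any order.
\begin{description}
\item[Rule 1.] If a vertex has defect larger than $K$ at level $i$, insert it at level $i$.
\item[Rule 2.] If a class $X\in\BB_i$ is disjoint from $W_{i-1}$, insert one vertex of $X$
at level $i-1$.
\item[Rule 3.] If a class $X\in\BB_i$ is large and has not been assigned a probe at level
$i$, choose a set $Y\subseteq X$ of $T$ vertices from distinct classes of $\Pi_{i-3}$. Find
a probe of $Y$, assign it to $X$, and insert its vertices at level $i-1$. If $Y$ has no
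probe, abort.
\end{description}
Each application of Rule~1 or~2 enlarges one of the sets $W_i$. The sets that are ever
classes of $\BB_i$ form a laminar family, so Rule~3 is applied at most $2n$ times per level.
Each application can be found and carried out by brute force in polynomial time. Hence the
process runs in time $n^{\Oof(1)}$ for every $C\le n$. If it does not abort, then in the end
\begin{equation}\label{eq:reps}
W_{i-1}\text{ meets every class of }\BB_i,\qquad\text{for }1\le i\le L.
\end{equation}

In the next four lemmas we assume that $C\ge\nu_{3r}(G)$. In particular,
\begin{equation}\label{eq:linear}
|\BB(W)|\le|\QQ_{3r}(W)|\le C(|W|+1)\qquad\text{for all }W\subseteq V.
\end{equation}

\begin{lemma}\label{lem:probe}
Every set $Y$ of $T$ vertices has a probe. Hence the process does not abort.
\end{lemma}
\begin{proof}
Call two vertices of $Y$ \emph{linked} if both lie in a set of size at most $K$ of the form
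$Y\cap N(y)$ or $Y\setminus N(y)$. By~\eqref{eq:linear}, there are at most $C(T+1)\le2CT$
different sets $Y\cap N(y)$. Since $T>2K$, each of them accounts for at most $K^2/2$ linked
pairs. So the graph of linked pairs has average degree at most $2CK^2$. By Tur\'an's
theorem, it has an independent set of size at least $T/(2CK^2+1)\ge3$.
\end{proof}

From now on, $W_i$, $\BB_i$, and $\Pi_i$ denote the final values unless stated otherwise.
The following lemma plays the role of the size bound in the Closure Lemma. Its first step is
the ``smaller half'' argument familiar from partition refinement~\cite{Hopcroft}.

\begin{lemma}\label{lem:size}
We have $|\BB_{L-2}|\le C\lambda^3$.
\end{lemma}
\begin{proof}
We begin by bounding the cost of Rule~1.

\begin{claim}\label{cl:rule1}
Rule~1 is applied at level $i$ at most $4|\Pi_{i-3}|/\sqrt K$ times.
\end{claim}
\begin{proof}
Call the final classes of $\Pi_{i-3}$ \emph{atoms}, and let $M$ be their number. Suppose
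that the rule inserts $y$. Every current class $X$ of $\BB_i$ with both \emph{sides}
$X\cap N(y)$ and $X\setminus N(y)$ non-empty gives a \emph{split}. Since $y$ ends up in
$W_{i-3}$, the two sides are unions of atoms, say of $n_1$ and $n_2$ atoms. The
\emph{weight} of the split is $\min(n_1,n_2,K)$.

A side contains at least as many atoms as the number of current classes of $\Pi_{i-3}$ that
it meets. As the defect of $y$ exceeds $K$, the splits given by this application have total
weight at least $K$.

Now consider the splits given by all applications at level $i$. For any two of them, either
the split sets are disjoint, or the later one is contained in a side of the earlier one.
Induction on $N$ shows that a union of $N\ge K$ atoms contains at most $N/K-1$ splits with
$n_1,n_2\ge K$. So these splits have total weight at most $M$.

For every other split, charge one unit to each atom of a side with $\min(n_1,n_2)$ atoms.
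This side has fewer than $K$ atoms. Between two consecutive charges to the same atom, the
number of atoms in the charged side drops by a factor of at least two. So every atom is
charged at most $\log K+1$ times. The total weight of all splits is thus at most
$M(\log K+2)\le4M\sqrt K$, and the claim follows.
\end{proof}

Put $x_i=|W_i|+1$ for $0\le i\le L$, and $x_{L+1}=1$. For $i<L$, at most $2|\BB_{i+1}|$ sets
are ever classes of $\BB_{i+1}$. Through Rules~2 and~3, each of them causes at most four
insertions at level $i$. Together with Claim~\ref{cl:rule1} and~\eqref{eq:linear}, this
gives
\[x_i\le x_{i+1}+8Cx_{i+1}+\frac{4C}{\sqrt K}\,x_{i-3}
\le\frac{\lambda}{4}\,x_{i+1}+\frac{1}{4\lambda^3}\,x_{i-3}
\qquad\text{for }3\le i\le L.\]
Let $m=\max_{0\le i\le L+1}\lambda^ix_i$. The inequality yields $\lambda^ix_i\le m/2$ for
$3\le i\le L$, so the maximum is attained at $i\le2$ or at $i=L+1$. By the choice of $L$ we
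have $\lambda^2(n+1)\le\lambda^{L+1}$, and hence $m=\lambda^{L+1}$. Therefore
$x_{L-2}\le\lambda^3$, and we conclude by~\eqref{eq:linear}.
\end{proof}

\paragraph*{From closed sets to flips.}
Let $D=KT$. The next lemma says that, after a flip, every vertex is adjacent to only a few
profile classes.

\begin{lemma}\label{lem:flip}
For every $0\le i\le L-3$ there is a $\BB_{i+2}$-flip $F_i$ of $G$ in which the
neighborhood of every vertex meets at most $3D^2$ classes of $\Pi_i$.
\end{lemma}
\begin{proof}
We first predict the neighborhood of each vertex $y$ from its neighbors in $W_{i+2}$. For a
large class $X\in\BB_{i+3}$, let $\delta_y(X)$ be the majority value of $E(y,\cdot)$ on the
probe assigned to $X$. For every other class $X\in\BB_{i+3}$, let $\delta_y(X)$ be the value
of $E(y,\cdot)$ on a fixed vertex of $X\cap W_{i+2}$, which exists by~\eqref{eq:reps}. Let
\[\Ex(y)=\{z\in V: E(y,z)\ne\delta_y(\BB_{i+3}(z))\}\]
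be the set of vertices on which the prediction fails.

\begin{claim}\label{cl:predict}
For every $y$ we have $\|\Ex(y)\|_i\le D$.
\end{claim}
\begin{proof}
If $E(y,\cdot)$ is constant on $X\in\BB_{i+3}$, then $\Ex(y)$ avoids $X$. The defect of $y$
at level $i+3$ is at most $K$, so there are at most $K$ other classes $X$. It suffices to
show that $\|\Ex(y)\cap X\|_i\le T$ for each of them. This is clear if $X$ is not large.

Let $X$ be large, and let $Y$ be the set chosen when Rule~3 was applied to $X$. The vertices
of $Y$ still lie in distinct classes of $\Pi_i$. One of the sets $X\cap N(y)$ and
$X\setminus N(y)$, call it $S$, satisfies $\|S\|_i\le K$. So $S$ contains at most $K$
vertices of $Y$, and hence at most one vertex of the probe. The majority value is therefore
correct on $X\setminus S$, that is, $\Ex(y)\cap X\subseteq S$.
\end{proof}

The function $\delta_y$ depends only on $N(y)\cap W_{i+2}$, and $\BB_{i+2}$ refines
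$\BB_{i+3}$. So there is a function $\delta$ on ordered pairs of classes of $\BB_{i+2}$ such
that, for $x\in X$ and $y\in Y$,
\[y\in\Ex(x)\quad\Longleftrightarrow\quad E(x,y)\ne\delta(X,Y).\]
It remains to make $\delta$ symmetric. Say that $X,Y\in\BB_{i+2}$ are \emph{in conflict} if
$\delta(X,Y)\ne\delta(Y,X)$. Call $X$ \emph{heavy} if $\|X\|_i>2D$, and \emph{light}
otherwise.

\begin{claim}\label{cl:conflict}
If $X$ is heavy, then the union $U$ of the classes in conflict with $X$ satisfies
$\|U\|_i\le2D$. In particular, all these classes are light.
\end{claim}
\begin{proof}
Otherwise, choose $2D+1$ vertices in $X$ and $2D+1$ vertices in $U$, all from distinct
classes of $\Pi_i$. For all chosen $x\in X$ and $u\in U$ we have $u\in\Ex(x)$ or
$x\in\Ex(u)$. Claim~\ref{cl:predict} then gives $(2D+1)^2\le2D(2D+1)$, a contradiction.
\end{proof}

Fix a vertex $a_X$ in every class $X\in\BB_{i+2}$, and define a symmetric function $d$ as
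follows.
\begin{itemize}
\item If $X$ and $Y$ are not in conflict, put $d(X,Y)=\delta(X,Y)$.
\item If they are in conflict, $X$ is light, and $Y$ is heavy, put
$d(X,Y)=d(Y,X)=\delta(X,Y)$.
\item If they are in conflict and both are light, put $d(X,Y)=E(a_X,a_Y)$.
\end{itemize}
By Claim~\ref{cl:conflict}, this covers all cases. Let $F_i$ be the flip given by $d$. A
neighbor in $F_i$ of a vertex $x\in X$ lies in $\Ex(x)$ or in a class $Y$ with
$d(X,Y)\ne\delta(X,Y)$.

If $X$ is heavy, these classes $Y$ together meet at most $2D$ classes of $\Pi_i$, by
Claim~\ref{cl:conflict}. If $X$ is light, then every such $Y$ is light and satisfies
$a_Y\in\Ex(a_X)$. So there are at most $D$ of them, and together they meet at most $2D^2$
classes of $\Pi_i$. In both cases the total is at most $D+2D^2\le3D^2$.
\end{proof}

The depth of the profiles now lets us pass from neighborhoods to balls.

\begin{lemma}\label{lem:balls}
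For $0\le i\le L-3$, every ball of radius $3r$ in $F_i$ meets at most $(1+3D^2)^{3r}$
classes of $\BB_i$.
\end{lemma}
\begin{proof}
Write $\QQ_s=\QQ_s(W_i)$. Let $\reach_s(x)$ be the set of classes of $\BB_i$ that meet the
ball of radius $s$ around $x$ in $F_i$. We prove by induction on $s\le3r$ that
$\reach_s(x)$ depends only on the class of $x$ in $\QQ_{s+1}$, and that it has at most
$(1+3D^2)^s$ elements. For $s=0$ this holds because $\QQ_1$ refines $\BB_i$.

Let $s\ge1$, and let $\ZZ(x)$ be the set of classes of $\QQ_s$ that contain a neighbor of
$x$ in $F_i$. Every $Z\in\QQ_s$ lies within one class of $\BB_{i+2}$. So whether
$Z\in\ZZ(x)$ is determined by $\BB_{i+2}(x)$ and $\pat(x,Z)$, and hence by the class of $x$
in $\QQ_{s+1}$. Since $\Pi_i$ refines $\QQ_s$, Lemma~\ref{lem:flip} gives
$|\ZZ(x)|\le3D^2$. By induction, $\reach_{s-1}$ is constant on each $Z\in\QQ_s$, and
\[\reach_s(x)=\{\BB_i(x)\}\cup\bigcup_{Z\in\ZZ(x)}\reach_{s-1}(Z).\]
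Both assertions follow.
\end{proof}

\paragraph*{Assembling the sequence.}
We now have everything needed for the algorithm.

\begin{rethree}
There is a deterministic algorithm that, given an $n$-vertex graph $G$ and an integer
$r\ge1$, outputs in time $n^{\Oof(1)}$ a construction sequence of $G$ of radius-$r$ width
at most $(2\lceil\nu_{3r}(G)\rceil)^{\Oof(r)}$.
\end{rethree}
\begin{proof}
Run the closure process for each $C\in\{1,\dots,n\}$. For every run that does not abort, we
build a construction sequence in stages $i=0,\dots,L-3$. We maintain the following invariant
at the start of stage $i$: the partition is $\BB_i$, all resolved pairs belong to
$R(\BB_{i+1})$, and the unresolved pairs in each zone of $\BB_i$ have a common value. This
holds for $i=0$, since $\BB_0$ consists of singletons.

In stage $i$, consider each zone of $\BB_{i+1}$ in turn. By~\eqref{eq:reps} and
Lemma~\ref{lem:forced}(c), its pairs outside $R(\BB_{i+2})$ have a common value $e$; if
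there are none, put $e=0$. Resolve every zone of $\BB_i$ contained in it whose unresolved
pairs have a value different from $e$. All newly resolved pairs belong to $R(\BB_{i+2})$,
and so do the old ones, by Lemma~\ref{lem:forced}(a). When all zones have been processed,
merge parts until the partition is $\BB_{i+1}$. This restores the invariant. After the last
stage, resolve all zones of $\BB_{L-2}$ and merge all its parts.

Compute the radius-$r$ width of each sequence obtained in this way, and output the best
one. All of this takes time $n^{\Oof(1)}$.

For the guarantee, consider the run with $C=\lceil\nu_{3r}(G)\rceil\le n$. It does not
abort, by Lemma~\ref{lem:probe}. During stage $i$, the current partition is refined by
$\BB_i$ and all resolved pairs belong to $R(\BB_{i+2})$. By Lemma~\ref{lem:forced}(b), a
vertex reachable from $v$ along at most $r$ resolved pairs is at distance at most $3r$ from
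$v$ in $F_i$. So by Lemma~\ref{lem:balls}, at most $(1+3D^2)^{3r}$ parts are reachable from
$v$. After the last stage there are at most $C\lambda^3$ parts altogether, by
Lemma~\ref{lem:size}. Since $D$ and $\lambda$ are polynomials in $C$, the width is
$(2C)^{\Oof(r)}$.
\end{proof}

\begin{reone}
There are a computable function $f$ and a deterministic algorithm that, given an $n$-vertex
graph $G$ and an integer $r\ge1$, outputs in time $n^{\Oof(1)}$ a construction sequence of
$G$ of radius-$r$ width at most $f\bigl(r,\mw_{4^{3r+1}}(G)\bigr)$.
\end{reone}
\begin{proof}
Use the algorithm of Theorem~\ref{thm:build}, and bound $\nu_{3r}(G)$ by
Theorem~\ref{thm:count}. This gives $f(r,k)=(2g(3r,k))^{\Oof(r)}$.
\end{proof}

The width in Theorem~\ref{thm:build} is polynomial in the profile complexity. So, as
in~\cite{EGKKPRS}, an almost linear number of profiles is still useful. The existence of the
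sequences in the next corollary is the main result of~\cite{DMPT}; we record that the same
algorithm finds them. Recall that a class is \emph{monadically dependent} if no first-order
transduction produces all graphs from it. We use the theorem of~\cite{DMMPT} that in such a
class, for every $\eta>0$, each non-empty vertex set $A$ has $\Oof(|A|^{1+\eta})$ subsets of
the form $N(v)\cap A$.

\begin{corollary}
Let $\CC$ be monadically dependent, let $r\ge1$, and let $\varepsilon>0$. On $n$-vertex
graphs from $\CC$, the algorithm of Theorem~\ref{thm:build} outputs sequences of radius-$r$
width $\Oof(n^\varepsilon)$.
\end{corollary}
\begin{proof}
Fix $j<3r$, $G\in\CC$, and $W\subseteq V$. In each class $Z\in\QQ_j(W)$ color one vertex
red and, if $|Z|\ge2$, another vertex blue. Let $A$ be the set of colored vertices. Form a
graph $H$ on $V$ by joining each $y\notin A$ to the red vertex of $Z$ if $1\in\pat(y,Z)$,
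and to the blue vertex of $Z$, if there is one, if $0\in\pat(y,Z)$. The neighborhood of $y$
in $H$ determines all its patterns on $\QQ_j(W)$.

With a unary predicate for $W$, the equivalence relation of $\QQ_j(W)$ is defined by a
first-order formula depending only on $j$. So the graphs $H$ arise from $\CC$ by one
transduction, and they form a monadically dependent class. Hence
\[|\QQ_{j+1}(W)|\le|W|+|A|+\Oof(|A|^{1+\eta})=\Oof(n^\eta\,|\QQ_j(W)|).\]
Thus $\nu_{3r}(G)=\Oof(n^{3r\eta})$, and it remains to choose $\eta$ small enough.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that merge-width can be approximated in polynomial time, with a guarantee that
does not depend on the size of the graph. Algorithms that require a construction sequence of
bounded width at a given radius, such as the one in~\cite{DT}, can therefore compute it
themselves.

We did not optimize the bounds, and two losses are substantial. The radius grows from $r$ to
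$4^{3r+1}$, and our bound on $f(r,k)$ is a tower of exponentials of height $\Oof(r)$. Both
losses come from Theorem~\ref{thm:count}. The algorithmic part uses profiles of depth only
$3r$ and is polynomial in their complexity. It would be interesting to know whether a linear
increase of the radius suffices, and whether $f$ can be made elementary. We also leave open
whether $\mw_r(G)$ can be approximated in polynomial time within a function of $r$ and
$\mw_r(G)$ itself.

\end{document}
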